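# Covariance selection under the operator norm: optimal rates on arbitrary graphs and the failure of maximum likelihood

Claude

*Autonomous unpublished manuscript*

**Abstract.** For Gaussian graphical models with a given graph, sharp operator norm rates have been available only when the graph can be cut into weakly overlapping blocks, as for bands and lattices. We show that for every graph with $p$ vertices and maximum degree $d$, the minimax squared risk is of order $(d+\log p)/n$ and is attained by inverting local blocks of the sample covariance matrix. The same estimator is optimal for precision matrices that decay in a general geometry, including expanders. The maximum likelihood estimator is not optimal. On suitable graphs with well-conditioned precision matrices it needs $n\gg d\sqrt p$ observations, so no polynomial in $d+\log p$ guarantees its consistency. The upper bound applies a block decomposition to the covariance of the error, where earlier work applied it to the error itself.

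## 1. Introduction

Let $X_1,\dots,X_n$ be independent $N(0,\Sigma)$ vectors in $\mathbb R^p$, $p\ge2$, and let $G$ be a given graph on $\{1,\dots,p\}$ with maximum degree $d$. In the covariance selection model of Dempster (1972), the precision matrix $\Omega=\Sigma^{-1}$ vanishes outside the diagonal and the edges of $G$. This is the basic Gaussian model for conditional independence. The graph may come from a spatial or network structure, or from a preceding selection step; see Lauritzen (1996) and Rue and Held (2005). We study estimation of $\Omega$ under the operator norm $\|\cdot\|$, which controls eigenvalues, eigenspaces and all quadratic forms at once.

Most of the high-dimensional theory treats $G$ as unknown, and the squared risk is then typically of order $d^2\log p/n$; see Ren et al. (2015) and Cai, Liu and Zhou (2016). When $G$ is given, one can regress each variable on its neighbours, as in Wiesel and Hero (2012) and Le and Zhong (2022). Combining the errors of the columns gives the bound $d(d+\log p)/n$, which still requires $n\gg d^2$. For likelihood-based estimators, the standard bounds either involve the total number of edges (Rothman et al., 2008) or depend on the $\ell_\infty$ norm of the inverse Fisher information (Ravikumar et al., 2011).

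Better rates are known for special graphs. Cai, Zhang and Zhou (2010) observed that a tapered covariance estimator is a combination of block diagonal matrices. Its error is therefore governed by the worst small block, and bandwidth and dimension enter additively. Hu and Negahban (2017) and Liu and Ren (2020) carried this idea over to bandable precision matrices, and Chen and Sanz-Alonso (2024) to lattices. These arguments need blocks with small boundaries, which an expander does not have. For a covariance matrix with an arbitrary known pattern, Levina and Vershynin (2012) and Chen, Gittens and Tropp (2012) obtained bounds linear in $d$ up to logarithms. Their estimator is linear in the sample covariance matrix and does not apply to a pattern in $\Omega$.

To our knowledge two questions have remained open: what the optimal rate is on a general graph, and whether the maximum likelihood estimator (MLE) attains it. We answer both. Let $\mathbb S_G$ be the space of symmetric matrices supported on the diagonal and the edges of $G$. For $M>1$ put

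$$\mathcal F(G,M)=\{\Omega\in\mathbb S_G:\ M^{-1}I\preceq\Omega\preceq MI\}.$$

**Theorem 1.** *For every graph $G$ and every $n$,*

$$\inf_{\hat\Omega}\sup_{\mathcal F(G,M)}\mathbb E\|\hat\Omega-\Omega\|^2\asymp\min\Big\{\frac{d+\log p}{n},\,1\Big\},$$

*with constants depending only on $M$.*

The upper bound resembles that of Cai, Zhang and Zhou in being governed by small blocks. The error matrix has no useful block structure. The set of its entries, however, splits into $p$ disjoint stars, and the operators that describe its covariance are block diagonal over these stars. This yields a comparison with a matrix of independent Gaussian entries in which only the worst block appears. The comparison involves the estimator itself, and the proof closes through a pair of self-bounding inequalities.

The MLE $\hat\Omega^{\rm ML}$ over $\mathbb S_G$ behaves very differently.

**Theorem 2.** *There are absolute constants $c,C>0$ with the following property. For every $m\in\{4,16,64,\dots\}$ and every integer $L\ge1$, there are a graph $G$ with $m^L\le p\le5m^L$ and $d\le4m$, and a matrix $\Omega\in\mathcal F(G,5)$, such that for every $n\ge4m+2$ the MLE exists almost surely and, with probability at least $0.9$,*

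$$\|\hat\Omega^{\rm ML}-\Omega\|\ge c^L\min\Big\{\frac{m^{1+L/2}}{n},\,1\Big\}-C\sqrt{\frac{Lm}{n}}. \tag{1}$$

Fix $L$ and let $m\to\infty$ with $n=m^{1+L/2}$. The MLE is then inconsistent, while the optimal error tends to zero like $m^{-L/4}$. Since $L$ is arbitrary, no sample size polynomial in $d+\log p$ suffices for the MLE. The cause is a second order bias that is collected from the whole graph and concentrated on a few entries.

Section 2 defines the estimator, and Section 3 proves Theorem 1. Section 4 treats precision matrices with decaying entries. Section 5 proves Theorem 2 and a matching upper bound for the MLE. The auxiliary lemmas are proved in Section 6.

## 2. Methodology

Let $N_i$ consist of $i$ and its neighbours, so that $|N_i|\le d+1$. For a matrix $A$ we write $A_i$ for its $i$th column, $A_N$ for the columns indexed by $N$, and $A_{NN'}$ for a submatrix. For a $p\times p$ matrix, $[A]_G$ is obtained by setting to zero all entries $(j,i)$ with $j\notin N_i$. The Frobenius norm and inner product are $\|\cdot\|_F$ and $\langle\cdot,\cdot\rangle$. Unless stated otherwise, $c$ and $C$ are positive constants depending only on $M$. Set

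$$\delta^2=\frac{d+1+\log p}{n}.$$

Let $\mathbf X$ be the $n\times p$ matrix with rows $X_l^T/\sqrt n$, and let $S=\mathbf X^T\mathbf X$.

### Estimation procedure

Let $Q_i$ be $(S_{N_iN_i})^{-1}$, padded with zeros to size $p\times p$. The *local inversion estimator* is

$$\hat\Omega_G=\tfrac12(F+F^T),\qquad F_i=Q_ie_i. \tag{2}$$

This is the neighbourhood regression estimator mentioned in the Introduction. What is new here is its analysis.

For a matrix $W$ with $p$ columns, define the norm of its worst block,

$$\|W\|_{\rm loc}=\max_j\|W_{N_j}\|.$$

The next lemma takes the place of the block decomposition of a tapering estimator.

**Lemma 1.** *If $A=[A]_G$, then*

$$\|WA\|_F\le\|W\|_{\rm loc}\|A\|_F\qquad\text{and}\qquad\|A\|\le\sqrt{d+1}\,\max_i\|A_i\|.$$

The pattern of $G$ is symmetric, so the first inequality also holds with $A^T$ in place of $A$.

## 3. Rate optimality under the operator norm

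### 3.1. Minimax upper bound

The following bound does not require $\Omega$ to be supported on $G$.

**Theorem 3.** *Let $G$ be any graph, let $M^{-1}I\preceq\Omega\preceq MI$, and put $R=\Omega-[\Omega]_G$. If $\delta\le c$, then*

$$\mathbb E\|\hat\Omega_G-\Omega\|^2\le C\Big(\frac{d+1+\log p}{n}+\|R\|^2+(d+1)\max_i\|R_i\|^2\Big).$$

For $\Omega\in\mathcal F(G,M)$ we have $R=0$. This gives the upper bound in Theorem 1, because the estimator $I$ can be used when $\delta>c$.

We need three lemmas. Let $\mathbf Y$ be an independent copy of $\mathbf X$. For a function $f$ of $\mathbf X$, write $\dot f$ for its derivative at $\mathbf X$ in the direction $\mathbf Y$. Given $\mathbf X$, $\dot f$ is a centred Gaussian vector. We shall repeatedly use

$$\operatorname{Var}\langle\mathbf Y,A\rangle\le\frac Mn\|A\|_F^2. \tag{3}$$

Part (i) of the next lemma is the Maurey–Pisier inequality (Pisier, 1986), and part (ii) is a standard comparison.

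**Lemma 2.** *Let $\Phi$ be a norm on a finite-dimensional Euclidean space, and let $q\in\{1,2\}$.*

*(i) Suppose that $n\ge2(d+1)$ and that $f$ is integrable and continuously differentiable on the set where all $\mathbf X_{N_i}$ have full column rank. Then*

$$\mathbb E\,\Phi(f-\mathbb Ef)^q\le(\pi/2)^q\,\mathbb E\,\Phi(\dot f)^q.$$

*(ii) If $\Gamma,\Gamma'$ are centred Gaussian and $\operatorname{Var}\langle A,\Gamma\rangle\le\operatorname{Var}\langle A,\Gamma'\rangle$ for all $A$, then $\mathbb E\Phi(\Gamma)^q\le\mathbb E\Phi(\Gamma')^q$.*

**Lemma 3.** *(i) If $\Gamma$ is a $p\times p$ matrix of independent $N(0,1)$ variables, then $\mathbb E\|[\Gamma]_G\|^2\le Cn\delta^2$.*

*(ii) Suppose that $\Gamma$ is an $n\times p$ matrix with independent centred Gaussian columns, whose covariance matrices are orthogonal projections of rank at most $s$. Then $\mathbb E\|\Gamma\|_{\rm loc}^2\le C(s+n\delta^2)$.*

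**Lemma 4.** *Let $\lambda=\max_i\|Q_i\|$. If $\delta\le c$, then $(d+1)\,\mathbb E[\lambda^3\mathbf 1\{\lambda>4M\}]\le C$.*

*Proof of Theorem 3.* It suffices to bound $F-\Omega$. Put $a=\|R\|+\sqrt{d+1}\max_i\|R_i\|$.

**Bias.** Let $F^0$ be defined like $F$, with $\Sigma$ in place of $S$. Restricting the identity $\Sigma\Omega_i=e_i$ to $N=N_i$ gives

$$F^0_{N,i}-\Omega_{N,i}=(\Sigma_{NN})^{-1}\Sigma_{NN^c}\Omega_{N^c,i}.$$

The right side has norm at most $M^2\|R_i\|$. Hence $\|F^0-\Omega\|\le Ca$ by Lemma 1.

The mean of an inverse Wishart matrix gives $\mathbb EF_i=nF_i^0/(n-|N_i|-1)$. Thus $\mathbb EF$ is $F^0$ times a diagonal matrix within $C\delta^2$ of $I$, and

$$\|\mathbb EF-\Omega\|\le C(\delta+a),\qquad\|\mathbb EF\|\le C(1+a). \tag{4}$$

**Variance.** Introduce

$$W=\mathbf XF,\qquad w=\|W\|_{\rm loc},\qquad P_i=\mathbf XQ_i\mathbf X^T.$$

Here $P_i$ is an orthogonal projection of rank at most $d+1$. Since $Q_iSQ_i=Q_i$, we have $\|\mathbf XQ_i\|^2\le\lambda$. Consequently

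$$\|F\|^2\le(d+1)\lambda^2,\qquad w^2\le(d+1)\lambda. \tag{5}$$

In particular $x=(\mathbb E\|F\|^2)^{1/2}$ and $y=(\mathbb Ew^2)^{1/2}$ are finite. Differentiating the inverse in (2) gives

$$\dot F_i=-Q_i\mathbf X^T\mathbf YF_i-Q_i\mathbf Y^TW_i, \tag{6}$$

$$\dot W_i=(I-P_i)\mathbf YF_i-\mathbf XQ_i\mathbf Y^TW_i. \tag{7}$$

Consider (6) first. For a $p\times p$ matrix $A$,

$$\langle A,\dot F\rangle=-\langle\mathbf Y,\ A'F^T+W(A'')^T\rangle,$$

where $A'$ has columns $\mathbf XQ_iA_i$ and $A''$ has columns $Q_iA_i$. We have

$$\|A'\|_F\le\sqrt\lambda\,\|[A]_G\|_F,\qquad\|A''\|_F\le\lambda\|[A]_G\|_F,\qquad A''=[A'']_G.$$

Lemma 1 and (3) now yield

$$\operatorname{Var}\big(\langle A,\dot F\rangle\mid\mathbf X\big)\le\frac Mn\big(\sqrt\lambda\,\|F\|+\lambda w\big)^2\|[A]_G\|_F^2.$$

So, given $\mathbf X$, $\dot F$ is dominated in the sense of Lemma 2(ii) by a multiple of the matrix in Lemma 3(i). It follows that

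$$\mathbb E\|F-\mathbb EF\|^2\le C\delta^2\,\mathbb E\big(\lambda\|F\|^2+\lambda^2w^2\big)\le C\delta^2(x^2+y^2+1). \tag{8}$$

In the last step we used (5) and Lemma 4 on the event $\{\lambda>4M\}$.

Next write (7) as $\dot W=\dot W^{(1)}-\dot W^{(2)}$, and let $A$ be an $n\times p$ matrix. Then

$$\langle A,\dot W^{(1)}\rangle=\langle\mathbf Y,A'F^T\rangle,\qquad\langle A,\dot W^{(2)}\rangle=\langle\mathbf Y,W(A'')^T\rangle,$$

where now $A'$ has columns $(I-P_i)A_i$ and $A''$ has columns $Q_i\mathbf X^TA_i=Q_i\mathbf X^TP_iA_i$. Again $A''=[A'']_G$. The two conditional variances are therefore at most

$$\frac Mn\|F\|^2\|A\|_F^2\qquad\text{and}\qquad\frac Mn\lambda w^2\sum_i\|P_iA_i\|^2.$$

Apply Lemma 2(ii) and Lemma 3(ii) conditionally on $\mathbf X$, with $s=n$ for the first term and $s=d+1$ for the second. The matrix $W$ is an odd function of $\mathbf X$, so $\mathbb EW=0$. Lemma 2(i), (5) and Lemma 4 give

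$$y^2\le Cx^2+C\delta^2\,\mathbb E(\lambda w^2)\le Cx^2+C\delta^2(y^2+1). \tag{9}$$

For small $\delta$, (9) implies $y\le C(x+1)$. Then (8) gives $x\le\|\mathbb EF\|+C\delta(x+1)$, and so $x\le C(1+a)$ by (4). Returning to (8), we obtain $\mathbb E\|F-\mathbb EF\|^2\le C\delta^2(1+a)^2$. Together with (4), this proves the theorem. ∎

### 3.2. Minimax lower bound

**Theorem 4.** *For every graph $G$,*

$$\inf_{\hat\Omega}\sup_{\mathcal F(G,M)}\mathbb E\|\hat\Omega-\Omega\|^2\ge c\min\Big\{\frac{d+\log p}{n},1\Big\}.$$

We adapt the two constructions of Cai, Zhang and Zhou (2010). Put $\epsilon_M=\min\{1/2,\,1-1/M\}$.

#### 3.2.1. The term $d/n$

The following form of Assouad's argument is used again in Section 4.

**Lemma 5.** *Let $\mathcal L,\mathcal R$ be disjoint sets of vertices. Let $A$ be a zero–one matrix supported on $\mathcal L\times\mathcal R$, with at most $s$ ones in each row. For $\theta\in\{0,1\}^{\mathcal L}$ put $\Omega_\theta=I+a(D_\theta A+A^TD_\theta)$, where $D_\theta=\operatorname{diag}(\theta)$. If $a\|A\|\le\epsilon_M$ and $na^2s\le1/8$, then $M^{-1}I\preceq\Omega_\theta\preceq MI$ and*

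$$\inf_{\hat\Omega}\max_\theta\mathbb E_\theta\|\hat\Omega-\Omega_\theta\|^2\ge a^2\|A\|^2/8.$$

For $d\ge1$, let $\mathcal R$ consist of one vertex of degree $d$, let $\mathcal L$ be its neighbours, and let $A$ indicate the edges between them. Then $s=1$ and $\|A\|^2=d$. The choice $a^2=\min\{1/(8n),\epsilon_M^2/d\}$ gives the lower bound $c\min\{d/n,1\}$.

#### 3.2.2. The term $\log p/n$

Let $\Omega^{(0)}=I$ and $\Omega^{(j)}=I+\epsilon e_je_j^T$ for $1\le j\le p$, where $\epsilon^2=\min\{\epsilon_M^2,\log p/n\}$. Write $f_j$ for the joint density of the sample under $\Omega^{(j)}$. For distinct $i,j\ge1$,

$$\int\frac{f_if_j}{f_0}=1,\qquad\int\frac{f_j^2}{f_0}=\Big(1+\frac{\epsilon^2}{1+2\epsilon}\Big)^{n/2}\le\sqrt p.$$

The $\chi^2$ divergence of $p^{-1}\sum_{j\ge1}f_j$ from $f_0$ is thus at most $(\sqrt p-1)/p\le1/4$. Their total variation distance is at most $1/4$. Every matrix $T$ satisfies

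$$\|T-I\|^2+\min_{j\ge1}\|T-\Omega^{(j)}\|^2\ge\epsilon^2/2.$$

Hence the maximum risk over these matrices is at least $3\epsilon^2/16$. This completes the proofs of Theorems 4 and 1. ∎

### 3.3. Discussion

Theorem 1 shows that the graph affects the rate only through its maximum degree. Cycles, expansion and treewidth play no role. Knowing the graph replaces the product $d^2\log p$ by the sum $d+\log p$.

**Remark 1.** Clipping the eigenvalues of an estimator to $[M^{-1},M]$ at most doubles its error, by Weyl's inequality. Inversion is bi-Lipschitz on matrices with such eigenvalues. Theorem 1 therefore also gives the minimax rate for $\Sigma$, although $\Sigma$ is usually dense.

**Remark 2.** Normality is used in Lemma 2 and in the inverse Wishart mean. We do not claim the result for general sub-Gaussian distributions.

## 4. Rate optimality for decaying precision matrices

Let $r(i,j)=r(j,i)\ge1$ measure the remoteness of distinct vertices, and let $G_k$ join $i$ and $j$ when $r(i,j)\le k$. We assume that, for some $c_0>0$,

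$$\begin{aligned}&G_k\text{ has maximum degree at most }k&&\text{for }k\ge1,\\&G_k\text{ has average degree at least }c_0k&&\text{for }1/c_0\le k\le p.\end{aligned} \tag{10}$$

The bandable case is $r(i,j)=2|i-j|$. More generally, take any connected vertex-transitive graph of bounded degree, and let $r(i,j)$ count the vertices other than $i$ that are at least as close to $i$ as $j$ is. Then (10) holds. This covers tori of any fixed dimension as well as Cayley expanders.

For $\alpha,M_1>0$ define

$$\mathcal G_\alpha=\{\Omega=(\omega_{ij}):\ M^{-1}I\preceq\Omega\preceq MI,\ \ |\omega_{ij}|\le M_1r(i,j)^{-\alpha-1}\text{ for }i\ne j\}.$$

**Theorem 5.** *Under (10), with constants depending only on $M,M_1,\alpha$ and $c_0$,*

$$\inf_{\hat\Omega}\sup_{\mathcal G_\alpha}\mathbb E\|\hat\Omega-\Omega\|^2\asymp\min\Big\{n^{-2\alpha/(2\alpha+1)}+\frac{\log p}{n},\ \frac pn,\ 1\Big\}.$$

*Proof.* By (10), the $l$th smallest of the numbers $r(i,\cdot)$ is at least $l$. So the columns of $R=\Omega-[\Omega]_{G_k}$ satisfy

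$$\|R_i\|_1\le M_1\sum_l\max(l,k)^{-\alpha-1}\le Ck^{-\alpha},\qquad\|R_i\|^2\le Ck^{-2\alpha-1}.$$

As $R$ is symmetric, $\|R\|\le Ck^{-\alpha}$. Theorem 3 with $G=G_k$ and $k=n^{1/(2\alpha+1)}$ gives the first term of the minimum. The complete graph gives the second, and the estimator $I$ gives the third. The last estimator also covers the cases in which $\delta>c$.

The diagonal matrices of Section 3.2.2 belong to $\mathcal G_\alpha$ and give the lower bound $c\min\{\log p/n,1\}$. It remains to prove the lower bound $ck/n$ for $k=\min\{n^{1/(2\alpha+1)},p\}$. If $k<1/c_0$, this follows from the diagonal bound.

Otherwise, split the vertices into $\mathcal L$ and $\mathcal R$ so that at least half the edges of $G_k$ cross. Let $A$ indicate the crossing edges. Then

$$k\ge\|A\|\ge\frac{c_0pk/4}{\sqrt{|\mathcal L||\mathcal R|}}\ge\frac{c_0k}{2}.$$

Take $a=\epsilon(nk)^{-1/2}\le\epsilon k^{-\alpha-1}$, with $\epsilon$ a small constant. The matrices of Lemma 5 then lie in $\mathcal G_\alpha$, and the lemma with $s=k$ gives the claim. ∎

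## 5. The maximum likelihood estimator

The MLE maximizes $\log\det K-\langle S,K\rangle$ over positive definite $K\in\mathbb S_G$. By strict concavity, it is the unique positive definite solution in $\mathbb S_G$ of $[K^{-1}]_G=[S]_G$, when a solution exists.

### 5.1. A second order expansion and an upper bound

Let $\mathcal I(A)=[\Sigma A\Sigma]_G$. This is a self-adjoint operator on $\mathbb S_G$ with spectrum in $[M^{-2},M^2]$. For symmetric $A$, define

$$\Pi(A)=\mathcal I^{-1}[\Sigma A\Sigma]_G,\qquad\Delta_1=-\mathcal I^{-1}[S-\Sigma]_G.$$

The map $\Pi$ fixes $\mathbb S_G$ and satisfies $\|\Pi(A)\|_F\le C\|A\|_F$. Write $\Delta=\hat\Omega^{\rm ML}-\Omega$. Since

$$(\Omega+\Delta)^{-1}=\Sigma-\Sigma\Delta\Sigma+\Sigma\Delta(\Omega+\Delta)^{-1}\Delta\Sigma,$$

the likelihood equation is equivalent to

$$\Delta=\Delta_1+\Pi\big(\Delta(\Omega+\Delta)^{-1}\Delta\big). \tag{11}$$

**Lemma 6.** *If $\delta\le c$, then $\mathbb E\|\Delta_1\|^2\le C\delta^2$. Moreover, if $\ell$ is a linear functional with $|\ell(A)|\le\|A\|_F$, then $\phi=\ell(\Pi(\Delta_1\Sigma\Delta_1))$ satisfies $\mathbb E|\phi-\mathbb E\phi|\le C\delta$.*

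**Lemma 7.** *There is $\epsilon_0=\epsilon_0(M)>0$ such that, if $\|\Delta\|\le\epsilon_0$ and $\|\Delta_1\|\le\epsilon_0$, then*

$$\|\Delta-\Delta_1-\Pi(\Delta_1\Sigma\Delta_1)\|_F\le C(\|\Delta\|+\|\Delta_1\|)\sqrt p\,\|\Delta_1\|^2.$$

The next result shows that Theorem 2 is sharp for each fixed $L$.

**Theorem 6.** *For $\eta\in(0,1)$ there is $C_\eta$, depending only on $\eta$ and $M$, with the following property. If $\Omega\in\mathcal F(G,M)$ and $C_\eta\sqrt p\,\delta^2\le1$, then with probability at least $1-\eta$ the MLE exists and*

$$\|\hat\Omega^{\rm ML}-\Omega\|\le C_\eta(\delta+\sqrt p\,\delta^2).$$

*Proof.* By Lemma 6, there is $K$ such that $\|\Delta_1\|\le K\delta$ with probability at least $1-\eta$. On this event consider the ball $\{D\in\mathbb S_G:\|D\|_F\le b\}$, where $b=K'\sqrt p\,\delta^2$. For large $C_\eta$, every $\Delta=\Delta_1+D$ with $D$ in this ball has norm at most $1/(2M)$. Hence

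$$\|\Pi(\Delta(\Omega+\Delta)^{-1}\Delta)\|_F\le C(\sqrt pK^2\delta^2+2K\delta b+b^2).$$

With $K'=2CK^2$ and $C_\eta$ large, the right side is at most $b$. Brouwer's theorem gives a solution of (11) with $\Delta-\Delta_1$ in the ball. ∎

### 5.2. A least favourable graph

We look for a model in which the second order bias $\mathbb E\,\Pi(\Delta_1\Sigma\Delta_1)$ has an operator norm comparable to its largest possible Frobenius norm. Expansions of this kind for the bias are classical (Cox and Snell, 1968). The construction iterates another classical fact: keeping only the positive entries of a Hadamard matrix increases its norm by a factor of order $\sqrt m$. See Davidson and Donsig (2007) for such multipliers.

In the rest of this section $M=5$, so all constants are absolute. Let $m=4^\nu$, let $J_4$ be the $4\times4$ matrix of ones, and put

$$H=(J_4/2-I_4)^{\otimes\nu},\qquad u=m^{-1/2}(1,\dots,1)^T\in\mathbb R^m.$$

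The matrix $H$ is symmetric and orthogonal, has entries $\pm m^{-1/2}$, and satisfies $Hu=u$. Let $B$ be the indicator matrix of its positive entries. Each row of $B$ has $\beta m$ ones, where $\beta=(1+m^{-1/2})/2$. Below, $I^j$ denotes the identity on $(\mathbb R^m)^{\otimes j}$.

**Two chains.** Take layers of vertices $U_j,V_j$ for $1\le j\le L$ and $U_j'$ for $1\le j<L$. Each layer with subscript $j$ is labelled by $[m]^j$. Define two independent Gaussian chains

$$U_L\to U'_{L-1}\to U_{L-1}\to\cdots\to U_1,\qquad V_L\to V_{L-1}\to\cdots\to V_1.$$

Both start from $N(0,I)$. Each step has the form $\xi\mapsto\frac12T\xi+\frac{\sqrt3}2\varepsilon$, with fresh standard Gaussian noise $\varepsilon$. We take

$$T=\begin{cases}I^j\otimes u^T&\text{for }U_{j+1}\to U_j'\text{ and }V_{j+1}\to V_j,\\ I^{j-1}\otimes H&\text{for }U_j'\to U_j.\end{cases}$$

Since $TT^T=I$, every layer has identity covariance. Let $\Sigma_U,\Sigma_V$ be the covariance matrices of the chains. Each has an inverse of the form $(I-\frac12\mathcal T)^T\mathcal D(I-\frac12\mathcal T)$, with $\|\mathcal T\|\le1$ and $I\preceq\mathcal D\preceq\frac43I$. These inverses therefore have eigenvalues in $[1/4,3]$.

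**The precision matrix.** Add two further layers $Z$ and $K$, both labelled by $[m]^L$, and put $\tilde H=I^{L-1}\otimes H$. Let $\Omega$ equal $\Sigma_U^{-1}\oplus\Sigma_V^{-1}\oplus I\oplus I$, except for the blocks

$$\Omega_{ZU_L}=\tau I,\qquad\Omega_{ZV_L}=\tau\tilde H$$

and their transposes. The number $\tau\in(0,1/40]$ is chosen later. The eigenvalues of $\Omega$ lie strictly between $1/5$ and $5$.

**Two graphs.** Let $E_j\subset U_j\times V_j$ be the support of $I^{j-1}\otimes B$, and put $E=\bigcup_jE_j$. The graph $G^-$ consists of $E$ and the off-diagonal support of $\Omega$. In it the vertices of $K$ are isolated.

For $z\in[m]^{L-1}$, let $C_z$ be the set of the $2m$ vertices of $U_L\cup V_L$ with labels in $\{z\}\times[m]$. The graph $G^+$ is obtained from $G^-$ by joining each vertex of $K$ with label in $\{z\}\times[m]$ to all of $C_z$. Both graphs have $m^L\le p\le5m^L$ and $d\le4m$.

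Both graphs also have a tree decomposition with bags of size at most $4m+2$. The bag of $z\in[m]^{j-1}$ contains all vertices with labels in $\{z\}\times[m]$ and, if $j>1$, the two vertices labelled $z$ in $U'_{j-1}$ and $V_{j-1}$. The MLE exists almost surely whenever $n$ is at least the largest clique size of a chordal cover (Buhl, 1993). It therefore exists for $n\ge4m+2$.

Let $\Pi_0$ be the map $\Pi$ for the graph $G^-$ at $\tau=0$. Let $\bar H$ be the symmetric $p\times p$ matrix with $\tilde H$ in the blocks $(U_L,V_L)$ and $(V_L,U_L)$, and zeros elsewhere. Put

$$\ell(A)=u^TA_{U_1V_1}u,$$

so that $|\ell(A)|\le\|A\|$. The next lemma shows that a perturbation of operator norm one in the last layer is amplified in the first.

**Lemma 8.** $\ |\ell(\Pi_0\bar H)|\ge32^{-L}m^{L/2}$.

### 5.3. Proof of Theorem 2

Let $\mu^\pm=\mathbb E\phi$ for the graph $G^\pm$, with $\phi$ as in Lemma 6. We first show that one of these two numbers is large.

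Let $\{A^{(k)}\}$ be a basis of $\mathbb S_G$ that is orthonormal for the inner product $\operatorname{tr}(A\Sigma A'\Sigma)$. Then $\Delta_1=-\sum_kA^{(k)}\langle A^{(k)},S-\Sigma\rangle$. The coefficients are uncorrelated with variance $2/n$, so

$$\mathbb E(\Delta_1\Sigma\Delta_1)=\frac2n\sum_kA^{(k)}\Sigma A^{(k)}. \tag{12}$$

The variables in $K$ are standard normal and independent of all the others. A basis for $G^+$ is thus obtained from one for $G^-$ by adding the matrices $(e_hv^T+ve_h^T)/\sqrt2$. Here $h\in K$ is joined to $C_z$, and $v$ runs through a $\Sigma$-orthonormal basis of the vectors supported on $C_z$. Such a matrix contributes $(e_he_h^T+vv^T)/n$ to (12). The sum of the $vv^T$ is $(\Sigma_{C_zC_z})^{-1}$, padded with zeros.

By the same independence, $\ell(\Pi(A))$ depends only on the block of $A$ outside $K$, and it is the same for both graphs. Therefore

$$\mu^+-\mu^-=\frac mn\,\ell\Big(\Pi\Big(\sum_z(\Sigma_{C_zC_z})^{-1}\Big)\Big).$$

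Integrating out $Z$ and the lower layers of the chains shows that $(U_L,V_L)$ has precision matrix

$$I-\tau^2\begin{pmatrix}I&\tilde H\\ \tilde H&I\end{pmatrix}.$$

This matrix is block diagonal over the sets $C_z$, so it equals $\sum_z(\Sigma_{C_zC_z})^{-1}$. Diagonal matrices are fixed by $\Pi$ and annihilated by $\ell$. Hence

$$\mu^+-\mu^-=-\frac{m\tau^2}{n}\,\ell(\Pi\bar H).$$

Introducing $\tau$ changes $\Sigma$ by at most $C\tau$ in operator norm. Consequently

$$\|\Pi\bar H-\Pi_0\bar H\|_F\le C\tau\|\bar H\|_F\le C\tau m^{L/2}.$$

Choose $\tau=c\,32^{-L}$ with $c$ small, and put $s=m^{1+L/2}/n$. By Lemma 8, one of the two graphs satisfies

$$|\mathbb E\phi|\ge c\,32^{-3L}s. \tag{13}$$

Call this graph $G$. The choice does not depend on $n$, because $n\,\mathbb E\phi$ does not.

For this graph, $\delta^2\le CLm/n$ and $\sqrt p\,\delta^2\le CLs$. We may assume that $\delta$ is smaller than any given absolute constant, since otherwise the right side of (1) is negative for large $C$. By Lemma 6 and Markov's inequality, with probability at least $0.9$,

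$$\|\Delta_1\|\le C\delta\le\epsilon_0\qquad\text{and}\qquad|\phi-\mathbb E\phi|\le C\delta.$$

On this event, if $\|\Delta\|>\epsilon_0$, then (1) holds for small $c$. If $\|\Delta\|\le\epsilon_0$, Lemma 7 gives

$$|\mathbb E\phi|\le|\ell(\Delta)|+C\delta+C(\|\Delta\|+\delta)\sqrt p\,\delta^2\le C(\|\Delta\|+\delta)(1+Ls).$$

Combining this with (13) yields

$$\|\Delta\|+\delta\ge c\,L^{-1}32^{-3L}\min\{s,1\},$$

which implies (1). ∎

**Remark 3.** Some edges of $G$ carry zero entries of $\Omega$. The quantity $n\,\mathbb E\phi$ is continuous in $\Omega$, so (13) survives a small perturbation, with half the constant. One may therefore take $G$ to be exactly the conditional independence graph.

**Remark 4.** Theorem 2 also applies to graphs of bounded degree. Given $\epsilon\in(0,1/4)$, fix $m$ so large that $c^L\ge m^{-\epsilon L}$, and let $L\to\infty$ with $n\asymp\sqrt p$. The error of the MLE is then at least of order $p^{-\epsilon}$, while local inversion achieves $p^{-1/4}\sqrt{\log p}$. Because of the factor $c^L$, we obtain an arbitrarily slow polynomial rate in this regime, but not inconsistency.

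## 6. Proofs of auxiliary lemmas

*Proof of Lemma 1.* The $j$th column of $WA$ is $W_{N_j}A_{N_j,j}$. The map $A\mapsto WA$ is thus block diagonal with blocks $W_{N_j}$, which proves the first claim. Each row of $A$ has at most $d+1$ nonzero entries. By the Cauchy–Schwarz inequality, $\|Av\|^2\le(d+1)\sum_iv_i^2\|A_i\|^2$, which proves the second. ∎

*Proof of Lemma 2.* (i) Put $\mathbf X(t)=\mathbf X\sin t+\mathbf Y\cos t$. Almost surely every matrix $(\mathbf X_{N_i},\mathbf Y_{N_i})$ has full column rank, and then so does $\mathbf X(t)_{N_i}$ for all $t$. Hence

$$f(\mathbf X)-f(\mathbf Y)=\int_0^{\pi/2}Df(\mathbf X(t))[\mathbf X'(t)]\,dt.$$

For each $t$, the pair $(\mathbf X(t),\mathbf X'(t))$ has the law of $(\mathbf X,\mathbf Y)$. Apply Jensen's inequality first in $\mathbf Y$ and then in $t$.

(ii) The vector $\Gamma'$ has the law of $\Gamma$ plus an independent centred Gaussian vector. Jensen's inequality gives the claim. ∎

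*Proof of Lemma 3.* (i) Theorem 3.1 of Bandeira and van Handel (2016) implies the following. A $p\times p$ matrix with independent $N(0,b_{ij}^2)$ entries has expected norm at most

$$C\Big(\max_i\|b_{i\cdot}\|+\max_j\|b_{\cdot j}\|+\max_{i,j}|b_{ij}|\sqrt{\log p}\Big).$$

Here this bound is at most $C\sqrt n\,\delta$. The norm has variance at most one, by the Gaussian Poincaré inequality.

(ii) For a unit vector $v$, the vector $\Gamma v$ is Gaussian, and its covariance has trace at most $s$ and norm at most one. So $\mathbb P(\|\Gamma v\|>\sqrt s+t)\le e^{-t^2/2}$. Take a $1/2$-net, of size at most $5^{d+1}$, of the unit vectors supported on each $N_j$. A union bound gives

$$\mathbb P\big(\|\Gamma\|_{\rm loc}>2(\sqrt s+t)\big)\le p\,5^{d+1}e^{-t^2/2}.$$

Integrating in $t$ completes the proof. ∎

*Proof of Lemma 4.* We have $\|Q_i\|\le M\|\tilde S_i^{-1}\|$, where $n\tilde S_i$ is a standard Wishart matrix of order $|N_i|$ with $n$ degrees of freedom.

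The smallest singular value of an $n\times k$ standard Gaussian matrix is below $\sqrt n-\sqrt k-t$ with probability at most $e^{-t^2/2}$ (Davidson and Szarek, 2001). For $d+1\le n/16$, this gives $\mathbb P(\lambda>4M)\le pe^{-n/32}$.

Each diagonal entry of $\tilde S_i^{-1}$ has the law of $n/\chi^2_{n-|N_i|+1}$. Bounding the norm by the trace gives $\mathbb E\lambda^6\le Cp(d+1)^6$. By the Cauchy–Schwarz inequality, the quantity in the lemma is at most $Cp(d+1)^4e^{-n/64}$. This is bounded when $\delta\le c$. ∎

*Proof of Lemma 5.* The eigenvalue bounds follow from $\|\Omega_\theta-I\|\le a\|A\|$. Choose a unit vector $v$ supported on $\mathcal R$ with $\|Av\|=\|A\|$. Then

$$\|\hat\Omega-\Omega_\theta\|^2\ge\sum_{i\in\mathcal L}\big((\hat\Omega v)_i-a\theta_i(Av)_i\big)^2.$$

Suppose that $\theta$ and $\theta'$ differ in one coordinate. The eigenvalues $\kappa_j$ of $\Omega_\theta^{-1}\Omega_{\theta'}$ lie in $[1/3,3]$, where $\kappa-1-\log\kappa\le(\kappa-1)^2$. The Kullback–Leibler divergence between the two laws of the sample is therefore at most

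$$\frac n2\sum_j(\kappa_j-1)^2\le2n\|\Omega_\theta-\Omega_{\theta'}\|_F^2\le4na^2s\le\frac12.$$

By Pinsker's inequality, their total variation distance is at most $1/2$. The two-point bound shows that the $i$th summand, averaged over $\theta$, has expectation at least $a^2(Av)_i^2/8$. Summing over $i$ proves the lemma. ∎

*Proof of Lemma 6.* For a $p\times p$ matrix $A$, put $A'=\mathcal I^{-1}[(A+A^T)/2]_G$. Then $\langle A,\dot\Delta_1\rangle=-2\langle\mathbf Y,\mathbf XA'\rangle$. Lemma 1 and (3) give

$$\operatorname{Var}\big(\langle A,\dot\Delta_1\rangle\mid\mathbf X\big)\le\frac Cn\|\mathbf X\|_{\rm loc}^2\|[A]_G\|_F^2. \tag{14}$$

By (3), Lemma 2(ii) and Lemma 3(ii) with $s=n$, we have $\mathbb E\|\mathbf X\|_{\rm loc}^2\le C$. The first claim now follows from (14), Lemma 2 and Lemma 3(i).

For the second claim, note that $\dot\phi=\langle A,\dot\Delta_1\rangle$ for a matrix $A$ that depends only on $\mathbf X$ and satisfies $\|A\|_F\le C\|\Delta_1\|$. Lemma 2(i) and (14) give

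$$\mathbb E|\phi-\mathbb E\phi|\le Cn^{-1/2}\,\mathbb E\big(\|\mathbf X\|_{\rm loc}\|\Delta_1\|\big)\le C\delta.\qquad∎$$

*Proof of Lemma 7.* Put $D=\Delta-\Delta_1$ and $\hat\Sigma=(\Omega+\Delta)^{-1}$. For $\epsilon_0\le1/(2M)$, we have $\|\hat\Sigma\|\le C$ and $\|\hat\Sigma-\Sigma\|\le C\|\Delta\|$. Moreover,

$$\Delta\hat\Sigma\Delta-\Delta_1\Sigma\Delta_1=\Delta_1(\hat\Sigma-\Sigma)\Delta_1+D\hat\Sigma\Delta+\Delta_1\hat\Sigma D.$$

By (11),

$$\|D-\Pi(\Delta_1\Sigma\Delta_1)\|_F\le C(\|\Delta\|+\|\Delta_1\|)\big(\sqrt p\,\|\Delta_1\|^2+\|D\|_F\big).$$

Also $\|\Pi(\Delta_1\Sigma\Delta_1)\|_F\le C\sqrt p\,\|\Delta_1\|^2$. For small $\epsilon_0$, these two bounds imply $\|D\|_F\le C\sqrt p\,\|\Delta_1\|^2$. Substituting this in the last display proves the lemma. ∎

*Proof of Lemma 8.* At $\tau=0$, the covariance matrix is block diagonal over the two chains, $Z$ and $K$. So the block of $\Pi_0\bar H$ between the two chains is the unique matrix $A$, supported on $E$, that satisfies

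$$[\Sigma_UA\Sigma_V]_E=[\Sigma_U\tilde H\Sigma_V]_E. \tag{15}$$

Here $\tilde H$ is placed in the block $(U_L,V_L)$, and $[\cdot]_E$ keeps the entries in $E$.

Let $Y_j$ be the matrix $I^{j-1}\otimes B$ placed in the block $(U_j,V_j)$. The normalized matrices $\bar Y_j=Y_j/\sqrt{\beta m^{j+1}}$ are orthonormal. We show that (15) can be solved within their span.

Put $t=1/8$ and $\rho=t/\sqrt m$. By construction,

$$\operatorname{Cov}(U_j,U_{j+1})=\tfrac14I^{j-1}\otimes H\otimes u^T,\qquad\operatorname{Cov}(V_j,V_{j+1})=\tfrac12I^j\otimes u^T.$$

The covariances between more distant layers are products of these.

Suppose that $I^{k-1}\otimes T$ is placed in the block $(U_k,V_k)$, where $T$ is $m\times m$, and multiply by $\Sigma_U$ on the left and by $\Sigma_V$ on the right. Since $Hu=u$, the block $(U_j,V_j)$ of the product is

$$\begin{cases}t^{k-j}(u^TTu)\;I^{j-1}\otimes H,&j<k,\\ I^{k-1}\otimes T,&j=k,\\ t^{j-k}\;I^{k-1}\otimes HT\otimes(uu^T)^{\otimes(j-k)},&j>k.\end{cases} \tag{16}$$

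We restrict these blocks to $E_j$, using four facts:

- $u^TBu=\beta m$ and $u^THu=1$;
- $H$ equals $m^{-1/2}$ on the support of $B$;
- all diagonal entries of $HB$ equal $\beta\sqrt m$;
- all entries of $uu^T$ equal $1/m$.

With $T=B$, (16) gives

$$[\Sigma_U\bar Y_k\Sigma_V]_E=\sum_jh_{jk}\bar Y_j,\qquad h_{jj}=1,\qquad h_{jk}=t\beta\rho^{|j-k|-1}\quad(j\ne k).$$

With $T=H$ and $k=L$, it gives

$$[\Sigma_U\tilde H\Sigma_V]_E=\sum_jb_j\bar Y_j,\qquad b_j=\sqrt\beta\,m^{L/2}\rho^{L-j}.$$

The matrix $h$ represents a positive definite operator on an invariant subspace, and it has unit diagonal. Hence $0<\det h\le1$, and $A=\sum_jx_j\bar Y_j$ with $x=h^{-1}b$.

By Cramer's rule, $|x_1|\det h$ is the absolute value of the determinant with columns $h_{\cdot2},\dots,h_{\cdot L},b$. For $j=1,\dots,L-1$ in turn, subtract $\rho$ times row $j+1$ from row $j$. The result is lower triangular. Its first $L-1$ diagonal entries equal $t\beta-\rho$, and its last equals $b_L$. Finally,

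$$t\beta-\rho=\frac t2(1-m^{-1/2})\ge\frac1{32},\qquad\ell(\Pi_0\bar H)=\sqrt\beta\,x_1.$$

Therefore $|\ell(\Pi_0\bar H)|\ge\beta m^{L/2}32^{-(L-1)}\ge32^{-L}m^{L/2}$. ∎
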